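\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\def\p#1{{\bP^{#1}}}

\title[Low rank aCM bundles]{Low rank aCM bundles on classical Grassmannians\\ and Hartshorne's splitting conjecture}
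\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Hartshorne's splitting conjecture for bundles of any fixed rank on $\p n$, $n\gg0$, which become nef, together with their duals, after a twist by at most a small multiple of $n^{3/2}/\log n$. We prove a similar statement on Grassmannians of all classical types.

As a consequence, Horrocks' criterion holds in all ranks up to a fixed power of the dimension on Lagrangian Grassmannians, on spinor varieties, on $\p\ell\times\p\ell$ and on its general hyperplane section.
\end{abstract}

\maketitle

\section{Introduction}
Let $X\subseteq\p N$ be a complex projective manifold of dimension $n$ with hyperplane class $h$. A vector bundle $\cE$ on $X$ is arithmetically Cohen--Macaulay (aCM) if
$$
H^i\big(X,\cE(t)\big)=0,\qquad 0<i<n,\quad t\in\bZ .
$$
It splits if it is a direct sum of line bundles.

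On $\p n$ all aCM bundles split \cite{Ho}, and on quadrics one only has to add the spinor bundles \cite{Kn}. Almost everywhere else they form wild families \cite{FP}, so one asks for a description in low rank, especially on Fano manifolds. This has mostly been obtained for one variety at a time: in rank $2$, for instance, by Arrondo and Gra\~na on the Grassmannian of lines in $\p4$ \cite{AG}, and by Casnati, Faenzi and Malaspina on $\p2\times\p2$ and its general hyperplane section \cite{CFM}. On Grassmannians of arbitrary dimension the irreducible homogeneous aCM bundles are known (\cite{CM}, \cite{DFR}, \cite{Fa}), while Ottaviani's splitting criterion \cite{Ot} requires many more vanishings than the aCM property.

The difficulty is a familiar one. Define the {\sl width} of $\cE$ by
$$
w(\cE):=\min\{\ u+v\ \vert\ u,v\in\bZ,\ \cE(u)\text{ and }\cE^\vee(v)\text{ are nef}\ \}.
$$
On the Fano manifolds that we consider, Castelnuovo--Mumford regularity reduces the study of aCM bundles of rank $r$ to those of width at most $(r+1)n$. One is then facing a case of Hartshorne's conjecture, which predicts that bundles of rank $2$, and more generally of any fixed rank, split on $\p n$ for $n\gg0$ (see \cite{Ha}).

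The Babylonian tower method of Barth--Van de Ven, Tyurin and Sato (\cite{BV}, \cite{Ty}, \cite{Sa}, \cite{Co}) proves the conjecture when the width is at most about $n/r^2$. In rank $2$, the results of Ran, Ballico--Chiantini and Holme--Schneider (\cite{Ra}, \cite{BC}, \cite{HS}) on smooth subvarieties of codimension $2$ cover first Chern classes up to about $2n$. These bounds are linear in $n$, with constants too small for our purpose. Moreover, on a Lagrangian Grassmannian the projective spaces to which one would like to restrict have dimension of order $\sqrt n$ only. Our aim is to overcome both obstacles.

We need some notation. By a {\sl classical Grassmannian} with parameters $(k,\ell)$ we mean either the variety of $k$--dimensional subspaces of $\bC^\ell$, $0<k<\ell$, or a connected component of the variety of isotropic $k$--dimensional subspaces of a symplectic or orthogonal space of dimension $2\ell$ or $2\ell+1$, $0<k\le\ell$. We take it in its minimal embedding, and we set
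$$
\kappa(X):=\min\{k,\ell-k\}\quad\text{if }k<\ell,\qquad\qquad \kappa(X):=\ell\quad\text{if }k=\ell .
$$
The case $k=\ell$ gives the Lagrangian Grassmannians and the spinor varieties. We also write $\Phi:=\p\ell\times\p\ell$ for the Segre variety and $F$ for its general hyperplane section. In all the statements $\ell,n\ge2$, and $c>0$ is an absolute constant.

Section \ref{sFacts} collects some facts on degrees and on restrictions to lines. In Sections \ref{sRoots} and \ref{sGaps} we prove the following splitting theorems, which assume neither stability nor any vanishing.

\medbreak
\noindent
{\bf Theorem A for $\p n$.}
{\it A vector bundle $\cE$ of rank $r$ on $\p n$ splits if
$$
r^{9/2}\max\{n,w(\cE)\}\le c\,\frac{n^{3/2}}{\log n}.
$$}
\medbreak

\noindent
{\bf Theorem A for $X$.}
{\it Let $X$ be a classical Grassmannian of dimension $n$ with parameters $(k,\ell)$. A vector bundle $\cE$ of rank $r\le\kappa(X)-2$ on $X$ splits if
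$$
r^{9/2}\max\{n,w(\cE)\}\le c\,\frac{n\sqrt\ell}{\log\ell}.
$$}
\medbreak

For example, a smooth subvariety of codimension $2$ of $\p n$ which is cut out by equations of degree at most a small multiple of $n^{3/2}/\log n$ is a complete intersection (Corollary \ref{cCI}). This should be compared with the linear bounds in \cite{BEL} and \cite{HS}.

In Sections \ref{sOne} and \ref{sTwo} we apply these theorems to aCM bundles.

\medbreak
\noindent
{\bf Theorem B for $X$.}
{\it On a classical Grassmannian $X$ with parameters $(k,\ell)$, every aCM bundle of rank $r\le\min\{\kappa(X)-2,\ c\,\ell^{1/12}\}$ splits.}
\medbreak

\noindent
{\bf Theorem B for $\Phi$ and $F$.}
{\it On $\Phi$ and on $F$, every aCM bundle of rank $r\le c\,\ell^{1/14}$ splits.}
\medbreak

The tautological subbundle of a Lagrangian Grassmannian or of a spinor variety is aCM \cite{Fa}. So is the pull--back of $\Omega^1_{\p\ell}(1)$ to $\Phi$ or $F$. Thus, for large $\ell$, the least rank of a non--split aCM bundle on these varieties lies between $c\,\ell^{1/14}$ and $\ell$. We do not determine it, we do not compute $c$, and we do not prove Hartshorne's conjecture for bundles of arbitrary width.

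The use of Segre classes to bound the discriminant of a rank $2$ bundle is due to Schneider (see \cite{HS}), and we extend it to every rank by means of a theorem of Schoenberg. This gives no control on unstable bundles. The main new step is Proposition \ref{pGap}: a gap of order $r^2(1+w(\cE)/n)\log n$ between two Harder--Narasimhan slopes forces the corresponding subsheaf to be a subbundle. The gaps that remain are small enough for Tyurin's argument.

Our general references are \cite{HL} and \cite{OSS} for semistable sheaves, and \cite{La} for nef bundles.

\section{Some facts on degrees and lines}
\label{sFacts}
Up to Section \ref{sGaps}, $X=G/P$ is either $\p n$, in which case we put $\ell:=n$, or a classical Grassmannian with $\kappa(X)\ge4$. We take $G$ simply connected. The variety $X$ is simply connected and arithmetically Gorenstein, and $\Pic(X)=\bZ h$.

For a class $z$ of codimension $j$ on $X$, or on a projective variety mapping birationally onto $X$, we set
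$$
\langle z\rangle:=\frac{z\cdot h^{n-j}}{h^n}.
$$
The slope of a torsion--free sheaf $\cG$ is $\mu(\cG):=\langle c_1(\cG)\rangle/\rk(\cG)$. Semistability always refers to slopes.

We will use an ordinary Grassmannian $\Gamma\subseteq X$. If $X$ is itself one, then $\Gamma:=X$. Otherwise fix maximal isotropic subspaces $W$ and $W^\vee$ in duality. If $k<\ell$, let $\Gamma$ parametrize the $k$--dimensional subspaces of $W$. If $k=\ell$, let $\Gamma$ parametrize the spaces $S\oplus S^\perp\subseteq W\oplus W^\vee$, where $S\subseteq W$ has dimension $\lfloor\ell/2\rfloor$; in the even orthogonal case we choose the component $X$ which contains them.

We have $\cO_X(1)\otimes\cO_\Gamma\cong\cO_\Gamma(e)$, with $e=2$ in the Lagrangian case and $e=1$ otherwise. We fix a linear subspace $\Lambda\cong\p m$ of $\Gamma$ of the largest dimension and a line $L\subseteq\Lambda$. Then
\begin{equation}
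\label{dims}
\ell/2\le m\le n\le\ell^2 .
\end{equation}

\begin{lemma}
\label{lDegree}
If $Z\subseteq X$ is a subvariety of codimension $j$, then $\langle Z\rangle\ge(2n)^{-j}$.
\end{lemma}
\begin{proof}
The group $K_0(X)$ is generated by the irreducible homogeneous bundles $\cE_\lambda$ (\cite{Pi}, \cite{Pa}). Let $\varpi$ be the weight of $\cO_X(1)$ and $\varrho$ the half sum of the positive roots. By Weyl's formula,
$$
\frac{\chi(\cE_\lambda(t))}{\chi(\cO_X(t))}=\rk(\cE_\lambda)\prod_\beta\left(1+\frac{(\lambda,\beta^\vee)}{t(\varpi,\beta^\vee)+(\varrho,\beta^\vee)}\right),
$$
where $\beta$ runs over the positive roots with $(\varpi,\beta^\vee)\ne0$. In the classical types $(\varpi,\beta^\vee)\in\{1,2\}$, so this is a power series in $1/(2t)$ with integer coefficients. Hence the same is true for $\chi(\cO_Z(t))/\chi(\cO_X(t))$. The first non--zero coefficient of the latter series is $2^j\langle Z\rangle\, n!/(n-j)!$, which is therefore at least $1$.
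\end{proof}

The next lemma is the Grauert--M\"ulich theorem for the translates of $L$.

\begin{lemma}
\label{lGM}
Let $\cG$ be a semistable torsion--free sheaf of rank at most $r$ on $X$. For general $g\in G$, the restriction of $\cG$ to $gL$ is a sum of line bundles whose degrees differ from $e\mu(\cG)$ by at most $2r$.
\end{lemma}
\begin{proof}
The evaluation map $G\times L\to X$ is smooth with connected fibres. Along $\{g\}\times L$ its relative tangent bundle is an extension of $T_L$ by the restriction of $G\times_P\operatorname{Lie}(P)$. Up to translation $L$ is an orbit of the subgroup $\operatorname{SL}_2$ attached to a root. So the latter restriction is filtered by line bundles whose degrees are Cartan integers, hence at least $-2$.

Assume that two consecutive entries of the generic splitting type differ by more than $2$. Let $\cG'$ be the corresponding step of the relative Harder--Narasimhan filtration of the pull--back of $\cG$, with quotient $\cG''$. On a general curve there is no non--zero map from the relative tangent bundle to $\mathcal Hom(\cG',\cG'')$. By the descent lemma (\cite{OSS}, Lemma II.2.1.2), $\cG'$ comes generically from a subsheaf of $\cG$. This subsheaf destabilizes $\cG$, because $\Pic(X)=\bZ h$.
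\end{proof}

Now let $\cQ$ be a bundle of rank $q$ on $\p m$, $m\ge2$, with splitting type $b=(b_1\ge\dots\ge b_q)$ on some line. We regard $\ch_2(\cQ)$ as a number and define
$$
\varepsilon(b):=\frac12\sum b_i^2-\ch_2(\cQ).
$$

\begin{lemma}
\label{lPlane}
Let $\Pi$ be a plane containing a line of type $b$. Then $h^1\big(\Pi,\cQ(t)\big)\le\varepsilon(b)$ for all $t$. Moreover, the splitting type of $\cQ$ on any line of $\Pi$ has its entries in $[b_q-\varepsilon(b),b_1+\varepsilon(b)]$.
\end{lemma}
\begin{proof}
Put $\cQ_0:=\bigoplus\cO_\Pi(b_i)$. The restriction sequences of the given line yield $h^0\big(\Pi,\cQ(t)\big)\le h^0\big(\Pi,\cQ_0(t)\big)$. By duality the same holds for $h^2$. By Riemann--Roch $\chi\big(\Pi,\cQ(t)\big)=\chi\big(\Pi,\cQ_0(t)\big)-\varepsilon(b)$, and the first assertion follows.

On the given line $\cQ$ is $(-b_q)$--regular. By Mumford's argument (\cite{Mu}, Lecture 14) it is $(\varepsilon(b)-b_q)$--regular on $\Pi$. Thus $\cQ(\varepsilon(b)-b_q)$ is globally generated on $\Pi$. This gives the lower bound for the entries, and $\cQ^\vee$ gives the upper one.
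\end{proof}

The following is Tyurin's argument (\cite{Ty}, see also \cite{Co}), in the quantitative form that we need.

\begin{proposition}
\label{pTower}
If $m\ge q^2\big(b_1-b_q+2\varepsilon(b)+2\big)$, then $\cQ$ splits.
\end{proposition}
\begin{proof}
Fix a point $x$ on a line of type $b$. By Lemma \ref{lPlane}, every splitting type $b'$ on a line through $x$ satisfies $b_1'-b_q'\le\delta:=b_1-b_q+2\varepsilon(b)$. Choose such a $b'$ with $\sum (b_i')^2$ maximal.

By semicontinuity the lines of type $b'$ form a closed subset $\Sigma$ of the space $\p{m-1}$ of lines through $x$. The bundle $\bigoplus\cO_{\p1}(b_i')$ has a smooth versal deformation space of dimension at most $q^2\delta/2$, so $\Sigma$ has codimension at most $q^2\delta/2$. It follows that $\dim\Sigma>q^2/2$. The Harder--Narasimhan filtrations on the lines define a morphism from $\Sigma$ to a flag variety of the fibre $\cQ_x$, which has smaller dimension. So this morphism contracts a complete curve.

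Let $B$ be the normalization of that curve, let $p\colon S\to B$ be the corresponding ruled surface, and let $H$ be the pull--back of the hyperplane class to $S$. The pull--back of $\cQ$ has a filtration with quotients of the form $p^*\cG_a\otimes\cO_S(aH)$, where $a$ runs over the distinct entries of $b'$. On the section lying over $x$ this filtration is a constant flag, so each $\cG_a$ is trivial. Since $H^2>0$, we obtain $\varepsilon(b')=0$. By Lemma \ref{lPlane} and Horrocks' theorem, $\cQ$ splits on a plane, hence on $\p m$.
\end{proof}

\section{Theorem A: the Chern roots}
\label{sRoots}
In this section and in the next one, $\cE$ is a bundle of rank $r\ge2$ satisfying the hypotheses of one of the two Theorems A. We put
$$
A:=\max\{n,w(\cE)\},\qquad\theta:=A/n .
$$
The letter $C$ denotes absolute constants, which may change from one formula to the next. Thanks to \eqref{dims}, by taking $c$ small we may assume
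\begin{equation}
\label{large}
n\ge m\ge C_0\,r^9\theta^2(\log n)^2,
\end{equation}
where the absolute constant $C_0$ is as large as we wish. In particular $2rA\le n^2$.

After twisting we may also assume that
\begin{equation}
\label{normal}
\cE(-A)\quad\text{and}\quad\cE^\vee(2A)\quad\text{are nef}.
\end{equation}
Then $\cE$ is ample and its Harder--Narasimhan slopes lie in $[A,2A]$. Notice that $\cE^\vee(3A)$ satisfies \eqref{normal} too. We will use the Fulton--Lazarsfeld theorem that the Schur classes of a nef bundle have non--negative degree on every subvariety (\cite{La}, Section 8.3).

We first show that the Chern classes of $\cE$ behave as on $\p n$. The idea of using Steenrod operations at many primes comes from the study of maps between classifying spaces \cite{AM}.

\begin{proposition}
\label{pChern}
For each $j$ we have $c_j(\cE)\in\bQ h^j$ in $H^{2j}(X,\bQ)$.
\end{proposition}
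\begin{proof}
We may assume $X\ne\p n$. Both tautological bundles of $\Gamma$ have rank at least $r+2$. After replacing $\Gamma$ by the dual Grassmannian if necessary, the quotient bundle has rank $m$. Sums of $r+2$ variable lines and a fixed subspace then give an embedding
$$
Y:=(\p a)^{r+2}\subseteq\Gamma,\qquad a:=\lfloor m/(r+2)\rfloor .
$$
Let $x_1,\dots,x_{r+2}$ be the hyperplane classes of the factors. They satisfy no relation in degree at most $a$, and $h$ restricts to $e\sum x_i$.

Let $\cU$ be the tautological subbundle of $X$. By Borel's presentation, the rational cohomology of $X$ is generated in codimension at most $r$ by the power sums of the Chern roots of $\cU$. When $k=\ell$ the odd ones suffice. These generators restrict to non--zero multiples of the corresponding power sums of the $x_i$, which are algebraically independent. Thus restriction to $Y$ is injective in codimension at most $r$, and its image consists of symmetric polynomials.

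Write $c_j$ and $s_j$ for the Chern classes of $\cE$ and for the power sums of its Chern roots, viewed in $\bZ[x_1,\dots,x_{r+2}]$. By symmetry it suffices to prove that $(\partial_1-\partial_2)c_j=0$ for $j\le r$.

We first prove this modulo a prime $p$ with $r^2<p\le a-r+1$. The first Steenrod power is a derivation which raises divisor classes to the $p$--th power. Hence
\begin{equation}
\label{Steenrod}
\sum_i x_i^p\,\partial_is_j=j\,s_{j+p-1},\qquad 1\le j\le r,
\end{equation}
in $\bF_p[x_1,\dots,x_{r+2}]$. The right hand side is a polynomial in $s_1,\dots,s_r$, because $p>r$.

Let $V$ be the space of vector fields over $\bF_p(x_1,\dots,x_{r+2})$ which annihilate $s_1,\dots,s_r$. It has dimension at least $2$. By Cramer's rule it is spanned by fields $v$ whose coefficients are polynomials of degree at most $r(r-1)/2$. Applying such a $v$ to \eqref{Steenrod} we get $\sum_ix_i^p\,v(\partial_is_j)=0$. Each $v(\partial_is_j)$ has degree less than $p$, so it vanishes. Differentiating $v(s_j)=0$, we see that $V$ is stable under differentiation of the coefficients.

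Now consider a basis of $V$ in reduced echelon form. The derivatives of its elements lie in $V$ and vanish in the pivot positions, so they are zero. The entries of the basis are quotients of polynomials of degree less than $p$, hence they are constant. Thus the constant fields in $V$ form a space of dimension at least $2$, which is stable under permutations of the variables. It contains a field with two different coordinates. Subtracting from it its image under the transposition of these coordinates, and permuting, we find $\partial_1-\partial_2\in V$.

It remains to bound the coefficients. By the positivity of Schur classes, those of $c_j$ lie between $0$ and those of $c_1^j$. Since $\langle c_1(\cE)\rangle\le n^2$, the coefficients of $(\partial_1-\partial_2)c_j$ are at most $n^{4r}$ in absolute value. By Chebyshev's estimate and \eqref{large}, the product of the primes considered above is at least $\exp(a/3)>n^{4r}$. So these coefficients vanish.
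\end{proof}

We can therefore write $c(\cE)=\prod_{i=1}^r(1+\alpha_ih)$ with $\alpha_i\in\bC$. We call the $\alpha_i$ the {\sl roots} of $\cE$.

Recall the following theorem of Schoenberg \cite{Sch}. Let $a_0+\dots+a_rz^r$ be a real polynomial with $a_0,a_r>0$, and assume that all minors of order at most $j$ of the infinite Toeplitz matrix $(a_{u-v})$ are non--negative. Then the polynomial has no zero with $\vert\arg z\vert<\pi j/(r+j-1)$.

\begin{proposition}
\label{pSector}
We have $\sum\vert\operatorname{Im}\alpha_i\vert\le Cr^3\theta$.
\end{proposition}
\begin{proof}
Apply Schoenberg's theorem to $\prod(1+\alpha_iz)$ with $j:=\lfloor n/r\rfloor$. The relevant minors are skew Schur polynomials in the $\alpha_i$ of degree at most $jr\le n$. They are sums of Schur polynomials, hence non--negative. We obtain $\vert\arg\alpha_i\vert\le\pi r^2/n\le\pi/4$. Thus $\vert\operatorname{Im}\alpha_i\vert\le(2\pi r^2/n)\operatorname{Re}\alpha_i$, and $\sum\operatorname{Re}\alpha_i\le2rA$.
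\end{proof}

\section{Theorem A: gaps between the slopes and the splitting}
\label{sGaps}
We will compare the roots of $\cE$ with its Harder--Narasimhan slopes. The Segre numbers of a quotient of $\cE$ satisfy a linear recurrence governed by the roots, while their growth is governed by the slopes.

Let $\cF$ be a proper non--zero step of the Harder--Narasimhan filtration of $\cE$. Let $\cQ:=\cE/\cF$ have rank $q$ and first Chern class $dh$, so that $0<d\le2rA\le n^2$. The image of $\wedge^q\cE\to\cO_X(d)$ is $\cI(d)$, where the ideal $\cI$ defines a scheme of codimension at least $2$.

The quotient $\cQ$ gives a rational section of the Grassmann bundle of rank $q$ quotients of $\cE$. The closure $\widetilde X$ of this section is the blow up of $\cI$. On it we have an exact sequence of vector bundles
$$
0\longrightarrow\widetilde\cF\longrightarrow\cE\otimes\cO_{\widetilde X}\longrightarrow\widetilde\cQ\longrightarrow0 ,
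$$
and $\widetilde\cQ$ is nef. If $D$ is the exceptional divisor, then
$$
\xi:=c_1(\widetilde\cQ)=dh-D
$$
is nef and relatively ample. If $D=0$, then $\widetilde X=X$ and $\cF$ is a subbundle of $\cE$.

Let $\sigma_i$ be the $i$--th complete symmetric function of the Chern roots of $\widetilde\cQ$. We also put
$$
\nu:=\mu_{\max}(\cQ)+r\le3A .
$$

\begin{lemma}
\label{lSegre}
If $i+j\le n$, then $0\le\langle\xi^j\sigma_i\rangle\le d^j\binom{i+q-1}{i}\nu^i$.
\end{lemma}
\begin{proof}
Products of $\sigma_i$ with powers of $\xi$ and $h$ have non--negative degree on effective cycles, in particular on $\widetilde X$ and on $D$. Hence $0\le\langle\xi^j\sigma_i\rangle\le d\langle\xi^{j-1}\sigma_i\rangle$ for $j\ge1$. So we may assume $j=0$ and $i\ge1$.

Take general linear sections $B\subseteq Y$ of $X$ of dimensions $1$ and $i$. The curve $B$ lies in the open set $Y^\circ\subseteq Y$ where $\cQ$ is locally free. By the Grauert--M\"ulich theorem for linear sections (\cite{HL}, Section 3.1), every subbundle of $\cQ\vert_B$ has degree at most $\nu h^n$ times its rank. The same then holds for $\Sym^t\cQ\vert_B$, with $t\nu$ in place of $\nu$. Therefore $h^0\big(B,\Sym^t\cQ(-u)\big)$ is zero for $u>t\nu$, and it is at most $\binom{t+q-1}{q-1}\big((t\nu-u)h^n+1\big)$ otherwise.

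The conormal bundle of $B$ in $Y$ is $\cO_B(-1)^{\oplus(i-1)}$. Filtering sections by their order of vanishing along $B$ and summing, we obtain
$$
h^0\big(Y^\circ,\Sym^t\cQ\big)\le\big(1+o(1)\big)\,\frac{t^{q-1}}{(q-1)!}\,\frac{(t\nu)^i}{i!}\,h^n\qquad(t\to\infty).
$$
Let $\widetilde Y\subseteq\widetilde X$ be the strict transform of $Y$. The tautological class of $\bP(\widetilde\cQ\vert_{\widetilde Y})$ is nef, and its top self--intersection is $\sigma_i\cdot h^{n-i}$. Thus
$$
h^0\big(\widetilde Y,\Sym^t\widetilde\cQ\big)=\big(\sigma_i\cdot h^{n-i}+o(1)\big)\frac{t^{i+q-1}}{(i+q-1)!}.
$$
These sections restrict injectively to $Y^\circ$, and the statement follows.
\end{proof}

Next we need an elementary estimate in the spirit of Tur\'an's power sum method. It says that a recurrent sequence which grows slowly on a long interval is almost independent of its large characteristic roots.

\begin{lemma}
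\label{lRecurrence}
Let $\sum u_it^i=N(t)/\prod_{i=1}^r(1-\alpha_it)$, where $N$ is a polynomial of degree at most $r-q$. Assume that $\vert u_i\vert\le M\nu^i$ for $0\le i\le K+1$, where $K\ge2r$. For $0<\gamma\le1$ put
$$
S:=\{\ i\ \vert\ \vert\alpha_i\vert\le(1+\gamma)\nu\ \},\qquad \sum v_it^i:=\Big(\sum u_it^i\Big)\prod_{i\in S}(1-\alpha_it).
$$
If $a\in\{0,1\}$ and $a>\vert S\vert-q$, then
$$
\vert v_a\vert\le M\nu^a\,r(6K)^r(1+\gamma)^{-K/2}.
$$
\end{lemma}
\begin{proof}
Rescaling $t$ we may assume $\nu=1$. Then $\vert v_i\vert\le3^{\vert S\vert}M$ for $i\le K+1$. Put $b:=r-\vert S\vert$. The product of $\sum v_it^i$ with $\prod_{i\notin S}(1-\alpha_it)$ has degree at most $r-q<a+b$. Hence $(v_i)_{i\ge a}$ satisfies the recurrence whose characteristic roots are the $\alpha_i$ with $i\notin S$. In particular $v_a=0$ if $b=0$.

Otherwise let $y_1,\dots,y_b$ be the inverses of these roots, so that $\vert y_i\vert<(1+\gamma)^{-1}$. The reversed sequence $w_i:=v_{a+K-i}$, $0\le i\le K$, is annihilated by $\prod(\tau-y_i)$, where $\tau$ is the shift. Newton's interpolation formula for $\tau^K$ gives
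$$
v_a=w_K=\sum_{j=0}^{b-1}H_{K-j}(y_1,\dots,y_{j+1})\Big(\prod_{i\le j}(\tau-y_i)w\Big)_0 .
$$
Here $H_{K-j}$ is the complete symmetric polynomial, which has $\binom Kj$ terms. Each summand is thus at most $K^j(1+\gamma)^{-(K-j)}2^j3^{\vert S\vert}M$ in absolute value.
\end{proof}

Let $\mu_1\ge\dots\ge\mu_r$ be the Harder--Narasimhan slopes of $\cE$, repeated according to rank.

\begin{proposition}
\label{pGap}
There is an absolute constant $C_1$ with the following property. If $\mu_{r-q}-\mu_{r-q+1}>C_1r^2\theta\log n$, then the step $\cF$ of rank $r-q$ is a subbundle of $\cE$.
\end{proposition}
\begin{proof}
Set $K:=\lfloor n/2\rfloor$ and $\gamma:=120r^2(\log n)/n$, so that $\gamma\le1$ by \eqref{large}. Let $S$ be as in Lemma \ref{lRecurrence}. In the cohomology of $\widetilde X$ we have
$$
\Big(\sum\sigma_it^i\Big)\prod_{i=1}^r(1-\alpha_iht)=\sum_{i=0}^{r-q}c_i(\widetilde\cF^\vee)t^i .
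$$
Fix $0\le j\le r^2/4$. It follows that the numbers $u_i:=\langle\xi^j\sigma_i\rangle$, $i\le n-j$, are the first coefficients of a series as in Lemma \ref{lRecurrence}. By Lemma \ref{lSegre} we can take $M=n^{2j+2r}$. Moreover
$$
M\nu\,r(6K)^r\le n^{4r^2},\qquad(1+\gamma)^{-K/2}\le\exp(-\gamma n/12)=n^{-10r^2}.
$$
So the bound in Lemma \ref{lRecurrence} is at most $n^{-6r^2}$.

We first determine $\vert S\vert$. If $\vert S\vert<q$, the lemma applies with $j=a=0$, which is absurd because then $v_0=1$. Thus at least $q$ roots satisfy $\vert\alpha_i\vert\le(1+\gamma)\nu$.

The same argument applies to $\cE^\vee(3A)$ and its Harder--Narasimhan quotient of rank $r-q$. It shows that at least $r-q$ roots satisfy
$$
\vert3A-\alpha_i\vert\le(1+\gamma)(3A-\mu_{r-q}+r),
$$
and hence $\vert\alpha_i\vert\ge\mu_{r-q}-r-3A\gamma$. On the other hand $(1+\gamma)\nu\le\mu_{r-q+1}+r+3A\gamma$. Choose $C_1$ so that $C_1r^2\theta\log n\ge2r+6A\gamma$. Then these $r-q$ roots are not indexed by $S$, and we conclude that $\vert S\vert=q$.

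We can now use Lemma \ref{lRecurrence} with $a=1$. Putting $d':=\sum_{i\in S}\alpha_i$, we get
$$
\big\vert\langle\xi^{j+1}\rangle-d'\langle\xi^j\rangle\big\vert\le n^{-6r^2},\qquad0\le j\le r^2/4 .
$$
Since $D$ is contracted to codimension at least $2$, we have $\langle\xi\rangle=d$. The case $j=0$ thus reads $\vert d-d'\vert\le n^{-6r^2}$. As $0\le\langle\xi^j\rangle\le n^{2j}$, we deduce
\begin{equation}
\label{tiny}
\langle\xi^jD\rangle=d\langle\xi^j\rangle-\langle\xi^{j+1}\rangle\le n^{-5r^2},\qquad0\le j\le r^2/4 .
\end{equation}

Assume that $D$ has an irreducible component $D_1$. Let $Z\subseteq X$ be its image and let $j$ be the dimension of the general fibre of $D_1\to Z$. Then $Z$ has codimension $j+1$. The fibres lie in Grassmannians, so $j\le q(r-q)\le r^2/4$. Since $\xi$ is nef and relatively ample, Lemma \ref{lDegree} gives
$$
\langle\xi^jD\rangle\ge\langle\xi^jD_1\rangle\ge\langle Z\rangle\ge(2n)^{-j-1}\ge n^{-r^2}.
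$$
This contradicts \eqref{tiny}. Hence $D=0$.
\end{proof}

We now have all the ingredients for the splitting theorems.

\medbreak
\noindent
{\it Proofs of Theorems A for $\p n$ and $X$.}
By Proposition \ref{pGap}, the steps of the Harder--Narasimhan filtration at the large gaps form a filtration of $\cE$ by subbundles. Let $\cQ$ be one of its graded pieces. The Harder--Narasimhan slopes of $\cQ$ lie in an interval of length $Cr^3\theta\log n$.

Replace $L\subseteq\Lambda$ by a general translate. Then $L$ avoids the singularities of all the Harder--Narasimhan factors. By Lemma \ref{lGM}, the splitting type $b$ of $\cQ$ on $L$ also lies in an interval of length $\delta\le Cr^3\theta\log n$.

Since $r\le m$, the Chern polynomial of $\cQ\vert_\Lambda$ divides that of $\cE\vert_\Lambda$. So its roots $\beta_i$ are some of the $e\alpha_i$. Let $\overline b$ be the common mean of the $b_i$ and of the $\beta_i$. By Proposition \ref{pSector},
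$$
2\varepsilon(b)=\sum(b_i-\overline b)^2-\sum(\beta_i-\overline b)^2\le r\delta^2+\sum(\operatorname{Im}\beta_i)^2\le Cr^7\theta^2(\log n)^2 .
$$
Thanks to \eqref{large}, Proposition \ref{pTower} shows that $\cQ\vert_\Lambda$ splits. Therefore
$$
\cE\vert_\Lambda\cong\bigoplus_{i=1}^r\cO_{\p m}(e\alpha_i).
$$
This proves Theorem A for $\p n$.

For a general $X$, we have learned that the $\alpha_i$ are real and that $(e\alpha_i)$ is the splitting type of $\cE$ on $L$. The Harder--Narasimhan filtration of $\cE$ restricts to a filtration of $\cE\vert_L$ by subbundles. Hence $(\mu_i)$ is majorized by $(\alpha_i)$, and $\sum\mu_i^2\le\sum\alpha_i^2$. On the other hand, Bogomolov's inequality for the Harder--Narasimhan factors $\cG$ gives
$$
\sum\alpha_i^2=\sum_\cG2\langle\ch_2(\cG)\rangle\le\sum_\cG2\langle\ch_2(\cG^{\vee\vee})\rangle\le\sum\mu_i^2 .
$$
So equality holds throughout. Each $\cG$ coincides with $\cG^{\vee\vee}$ outside a set of codimension at least $3$, and $\cG^{\vee\vee}$ attains equality in Bogomolov's inequality.

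A semistable reflexive sheaf attaining equality is an iterated extension of projectively flat bundles (\cite{Na}, Theorem IV.4.1). Since $X$ is simply connected and $H^1\big(X,\cO_X(t)\big)=0$ for all $t$, each $\cG^{\vee\vee}$ splits. Thus the restriction of $\cE$ to a general linear section of dimension $2$ is an iterated extension of line bundles $\cO(t)$. This surface is aCM, so the restriction splits.

Finally we go back up through the linear sections. Let $Y'$ be a hyperplane section of a smooth linear section $Y$, with $\dim Y'\ge2$ and $\cE\vert_{Y'}\cong\bigoplus\cO_{Y'}(a_i)$. The maps $H^1\big(Y,\cE(t-1)\big)\to H^1\big(Y,\cE(t)\big)$ are surjective for all $t$, so all these groups vanish. Hence the isomorphism lifts to a map $\bigoplus\cO_Y(a_i)\to\cE\vert_Y$, whose determinant is a non--zero constant. By induction $\cE$ splits.
\qed
\medbreak

\begin{corollary}
\label{cCI}
There is an absolute constant $c'>0$ such that every smooth subvariety $Y\subseteq\p n$ of codimension $2$, cut out scheme--theoretically by equations of degree at most $d\le c'n^{3/2}/\log n$, is a complete intersection.
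\end{corollary}
\begin{proof}
If $c'$ is small, then $n$ is large. By the Barth--Larsen theorem $\det\cN_{Y\vert\p n}\cong\cO_Y(a)$ for some $a$. The Hartshorne--Serre correspondence gives a rank $2$ bundle $\cE$ and an exact sequence (see \cite{Ha})
$$
0\longrightarrow\cO_{\p n}\longrightarrow\cE\longrightarrow\cI_{Y\vert\p n}(a)\longrightarrow0 .
$$
We have $0\le a\le2d$, because $\cN_{Y\vert\p n}$ and $\cN_{Y\vert\p n}^\vee(d)$ are globally generated. The sequence shows that $\cE(d)\cong\cE^\vee(a+d)$ is globally generated, so $w(\cE)\le4d$. By Theorem A the bundle $\cE$ splits.
\end{proof}

\section{The cases of Picard number one}
\label{sOne}
In this section we bound the width of aCM bundles. The argument works on any arithmetically Gorenstein manifold, with slopes normalized as before.

\begin{proposition}
\label{pWidth}
Let $X\subseteq\p N$ be an arithmetically Gorenstein manifold of dimension $n\ge2$ with $\omega_X\cong\cO_X(s-n-1)$. Every aCM bundle $\cE$ of rank $r$ on $X$ has a filtration whose graded pieces are aCM bundles of width at most $(r+1)s$.
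\end{proposition}
\begin{proof}
Let $\pi\colon X\to\p n$ be a finite linear projection. By Horrocks' theorem $\pi_*\cE$ splits. Let $\cF$ be a proper non--zero step of the Harder--Narasimhan filtration of $\cE$, with quotient $\cQ$. For a semistable sheaf $\cG$ on $\p n$, the pull--back $\pi^*\cG$ is semistable of the same slope, and
$$
\Hom(\cG,\pi_*\cQ)\cong\Hom(\pi^*\cG,\cQ),\qquad\Hom(\pi_*\cF,\cG)\cong\Hom\big(\cF,\pi^*\cG(s)\big).
$$
Hence $\mu_{\max}(\pi_*\cQ)\le\mu_{\max}(\cQ)$ and $\mu_{\min}(\pi_*\cF)\ge\mu_{\min}(\cF)-s$.

If $\mu_{\min}(\cF)-\mu_{\max}(\cQ)>s$, then $\pi_*\cF$ is a step of the Harder--Narasimhan filtration of the split bundle $\pi_*\cE$. So $\pi_*\cF$ and $\pi_*\cQ$ split. It follows that $\cF$ and $\cQ$ are locally free and aCM.

By induction on the rank we may therefore assume $\mu_{\max}(\cE)-\mu_{\min}(\cE)\le(r-1)s$. For $u:=\lfloor s-\mu_{\min}(\cE)\rfloor$ we have
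$$
H^n\big(X,\cE(u-n)\big)^\vee\cong\Hom\big(\cE,\cO_X(s-1-u)\big)=0 .
$$
Thus $\cE(u)$ is $0$--regular, hence globally generated. The bundle $\cE^\vee$ is aCM too, so $\cE^\vee(v)$ is globally generated for $v:=\lfloor s+\mu_{\max}(\cE)\rfloor$. Finally $u+v\le(r+1)s$.
\end{proof}

\medbreak
\noindent
{\it Proof of Theorem B for $X$.}
We may assume $r\ge2$. Here $s\le n$, because $X$ is Fano. So the graded pieces given by Proposition \ref{pWidth} have width at most $(r+1)n$. Theorem A applies to them as soon as $r^{9/2}(r+1)$ is at most a small multiple of $\sqrt\ell/\log\ell$. This holds for $r\le c\,\ell^{1/12}$, after decreasing $c$. Hence $\cE$ is an iterated extension of line bundles, and it splits because $H^1\big(X,\cO_X(t)\big)=0$ for all $t$.
\qed

\section{The cases of Picard number two}
\label{sTwo}
Let $Y$ be either $\Phi$ or $F$, with its two projections $p_1,p_2\colon Y\to\p\ell$. Their fibres are linear spaces of dimension $\ell$ on $\Phi$ and $\ell-1$ on $F$. Both varieties are arithmetically Gorenstein with $s=\ell$.

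We may assume that $\ell$ is large. Then $H^1(Y,\mathcal L)=0$ for every line bundle $\mathcal L$: on $\Phi$ this is the K\"unneth formula, and on $F$ it follows from the restriction sequence. Thus iterated extensions of line bundles split.

\medbreak
\noindent
{\it Proof of Theorem B for $\Phi$ and $F$.}
By Proposition \ref{pWidth} we may assume that $\cE$ and $\cE^\vee(A)$ are nef, where $A:=(r+1)\ell$. By Theorem A for projective spaces, $\cE$ splits on every fibre of $p_1$ and of $p_2$. The splitting type is determined by the Chern classes, because $r<\ell$. So it is the same on all the fibres of $p_1$. Cohomology and base change then yield a filtration of $\cE$ by subbundles with graded pieces
$$
p_1^*\cG_i\otimes p_2^*\cO_{\p\ell}(a_i),
$$
where the $\cG_i$ are vector bundles on $\p\ell$. It suffices to show that they split.

Let $\Lambda$ be a fibre of $p_2$, which $p_1$ identifies with $\p\ell$ or with a hyperplane. The bundle $\cE\vert_\Lambda$ is a sum of line bundles of degrees in $[0,A]$, and it is filtered by subbundles with graded pieces $\cG_i\vert_\Lambda$. Let $\cF$ be one of these subbundles, of rank $q$. Its Chern polynomial divides that of $\cE\vert_\Lambda$, so $\det\cF$ is nef. The bundle $\cF^\vee(A)$ is nef too, being a quotient of $\cE^\vee(A)\vert_\Lambda$. From $\cF\cong\wedge^{q-1}\cF^\vee\otimes\det\cF$ we deduce that $\cF(rA)$ is nef.

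Hence each $\cG_i\vert_\Lambda(rA)$ is nef. The same argument for $\cE^\vee(A)$ shows that $\cG_i^\vee\vert_\Lambda\big((r+1)A\big)$ is nef. Therefore
$$
w(\cG_i\vert_\Lambda)\le(2r+1)(r+1)\ell .
$$
For $r\le c\,\ell^{1/14}$ with $c$ small, Theorem A applies to $\cG_i\vert_\Lambda$. So this bundle splits, and by Horrocks' theorem $\cG_i$ splits as well.
\qed

\end{document}
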